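\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Half}{\mathbb{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\epsilon}
\newcommand{\vp}{\varphi}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\real}{\operatorname{Re}}
\newcommand{\imag}{\operatorname{Im}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Rate of convergence of the $q=4$ interface]{On the rate of convergence of the $q=4$ random-cluster interface to SLE$_4$}
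\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Schramm--Loewner evolution, random-cluster model, four-state Potts model, logarithmic corrections}
\subjclass[2020]{Primary 60J67; Secondary 60K35, 82B27}

\begin{abstract}
We show that the critical square-lattice random-cluster interface with $q=4$ approaches SLE$_4$ at logarithmic speed, and we identify the first correction. In an arbitrary Dobrushin domain, the error in Schramm's left-passage formula at lattice distance $d$ from the boundary is an explicit conformal invariant divided by $\log d$, up to $o(1/\log d)$. To the same precision, the driving function has the first two moments of that of SLE$_\kappa$ with $\kappa=4+2/\log d$. Its distance to Brownian motion lies between two powers of $1/\log d$.
\end{abstract}

\maketitle

\section{Introduction}

Interfaces in critical planar lattice models are expected, and in a growing number of cases known, to converge to Schramm's curves SLE$_\kappa$. In~\cite{SchICM} Schramm asked how fast this convergence takes place. The answers found so far are power laws. For loop-erased random walk they were obtained by Bene\v{s}, Johansson Viklund, and Kozdron~\cite{BJK} for the driving function and by Johansson Viklund~\cite{JV} for the path. For site percolation on the triangular lattice they were obtained in~\cite{BCL,MNW} for crossing probabilities and in~\cite{BR} for the exploration path. Each of these results rests on an observable that is harmonic or holomorphic up to a polynomially small error.

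The random-cluster model with $q=4$ represents the four-state Potts model, and $q=4$ is the largest cluster weight with a continuous phase transition. Its conformal invariance was proved recently in~\cite{ADHLM} and~\cite{OAI}, building on the convergence of the six-vertex height function~\cite{DKLM}. These theorems give no rate. Renormalization group arguments predict that a marginal perturbation produces logarithmic corrections at $q=4$; see~\cite{CNS,SS}, and~\cite{AA} for cluster geometry. Such corrections have been seen numerically in crossing probabilities~\cite{FS}.

In this paper we answer Schramm's question for this model. The rate is logarithmic, and its leading term can be computed in every domain.

\subsection{Statement of the main results and outline of the paper}

Let $(D,a,b)$ be a Dobrushin domain on the lattice of mesh one, and let $\gamma$ be the critical $q=4$ interface from $a$ to $b$; definitions are in Section~\ref{prelim}. Write $P_D(z)$ for the probability that $z$ lies to the left of $\gamma$, and $d(z)=\dist(z,\partial D)$. Let $\theta(z)/\pi$ be the harmonic measure of the left boundary arc seen from $z$. By Schramm's formula~\cite{SchF}, this is the value of $P_D(z)$ for SLE$_4$. Finally, let
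\[
\Lambda(\theta)=-\int_0^\theta\log(2\sin t)\,dt
\]
be the Lobachevsky function, whose only zero in $(0,\pi)$ is $\pi/2$.

\begin{theorem}\label{main}
As $d(z)\to\infty$, uniformly over all Dobrushin domains $D$ and all $z\in D$,
\[
P_D(z)=\frac{\theta(z)}{\pi}+\frac{\Lambda(\theta(z))}{\pi\log d(z)}+o\left(\frac1{\log d(z)}\right).
\]
\end{theorem}

Now map $(D,a,b)$ conformally onto $(\Half,0,\infty)$. Let $R$ be the distance from the preimage of $i$ to $\partial D$, and let $W$ be the driving function of the image of $\gamma$.

\begin{theorem}\label{driving}
Fix $T<\infty$ and $\ee>0$. The following hold as $R\to\infty$, uniformly in $D$.
\begin{itemize}
\item[(i)] Uniformly over stopping times $\tau\le T$ such that $|W|\le T$ on $[0,\tau]$,
\[
\E[W_\tau]=o\Big(\frac1{\log R}\Big),\qquad
\E[W_\tau^2]=\Big(4+\frac2{\log R}\Big)\E[\tau]+o\Big(\frac1{\log R}\Big).
\]
\item[(ii)] Let $B$ be standard Brownian motion. The Prokhorov distance between the laws of $W$ and $2B$ on $C[0,T]$ is at least $c(T)/\log R$ and at most $(\log R)^{-1/6+\ee}$.
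\end{itemize}
\end{theorem}

The only scaling limit theorem that we use for the model is the qualitative convergence of its loops in the whole plane. It is taken from the recent preprint~\cite{OAI} and stated as Theorem~\ref{input}.

The proof has three main steps. In Section~\ref{local} we show that a local observable which transforms like a vector is, when seen from afar, a multiple of the gradient of $P_D$. The error is polynomially small although the input is qualitative. This comes from compactness followed by iteration over scales, a scheme familiar from homogenization~\cite{AL}.

In Section~\ref{winding} we apply this at every scale to the observable in which $\gamma$ is weighted by its winding. This observable is the $q=4$ form, due to Duminil-Copin~\cite{DC}, of Smirnov's parafermionic observable~\cite{Smi}. We find that it equals about $\log d$ times $\nabla P_D$, plus an explicit term.

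The winding observable is exactly divergence free, whereas the explicit term is not. This determines $\Delta P_D$ to order $1/\log d$, and Theorem~\ref{main} follows in Section~\ref{proofmain}.

Theorem~\ref{driving} is deduced in Section~\ref{moments}, and Section~\ref{remarks} comments on optimality. Two technical inputs are deferred to the appendices.

\section{Notation and preliminaries}\label{prelim}

Constants $c,C$ may change from line to line. We identify vectors with complex numbers, so that $\nabla=\partial_x+i\partial_y$.

\subsection{Tiles and Dobrushin domains}

A \emph{tile} is a unit square centered at a point of $\Z^2$. Tile corners are colored alternately black and white. Let $B_r$ be the union of the tiles centered in $[-r,r]^2$.

A \emph{configuration} selects one diagonal, black or white, in each tile. In each of the two resulting triangles we draw the quarter circle that joins the midpoints of the legs. These quarter circles form disjoint curves, called \emph{strands}, with a black path on one side and a white path on the other. If configurations are weighted by $2^{\#\text{loops}}$, the black diagonals form the critical random-cluster model with $q=4$.

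We write $\PP$ for the unique infinite-volume measure, with each loop oriented by an independent fair coin. It is invariant under all symmetries of the tiling, including those that exchange the colors. In a finite region, given the directions of the strands that cross its boundary, all oriented configurations are equally likely.

A \emph{Dobrushin domain} is a bounded simply connected domain $D$ whose boundary, in the sense of prime ends, consists of two tile sides $a,b$, a black path, and a white path. Either color may be on the left. We also write $a,b$ for the midpoints of these sides, and $D\supset B_r$ means that $D$ contains the interior of $B_r$. A configuration in $D$ consists of loops and one strand $\gamma$ from $a$ to $b$. Its law, with the loops oriented by fair coins, is $\PP_D$.

Let $\Phi=\Phi_D$ map $(D,a,b)$ conformally onto $(\{0<\imag z<\pi\},-\infty,+\infty)$. Then $\theta=\imag\Phi$, and the conformal radius is
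\begin{equation}\label{crad}
\rad_D=2\sin\theta/|\Phi'|\asymp d.
\end{equation}

If we explore $\gamma$ from either end and delete the triangles it visits, the rest of $\gamma$ is the interface of a smaller Dobrushin domain. This is the domain Markov property. Each new boundary point is within distance two of the corresponding side of the curve. By the Beurling estimate, the functions $\theta$ of the new domain and of the slit domain therefore differ by $O(d^{-1/4})$. Errors of this kind, and the effect of a single step of $\gamma$, are negligible below.

\subsection{Crossing estimates}

We use the monotonicity of the model in its boundary conditions and the following standard facts; see~\cite{DST} and~\cite[Section~2]{DM}.
\begin{itemize}
\item[(R1)] Whatever the boundary conditions, $B_{2r}\setminus B_r$ contains a circuit of a given color with probability at least $c$. The same holds for crossings of rectangles at macroscopic distance from the boundary. Consequently, a part of the annulus whose boundary inside the annulus is black has a white crossing with probability at most $1-c$, and vice versa.
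\item[(R2)] For $R\ge2r$, the law of the unoriented configuration in $B_r$ under any boundary conditions on $B_R$ has density between $c$ and $C$, and equal to $1+O((r/R)^c)$, with respect to $\PP$.
\item[(R3)] The number of strands that cross $B_{2r}\setminus B_r$ has uniformly exponential tails. The probability of four crossings of an annulus is quasi-multiplicative.
\end{itemize}
By (R1), $\gamma$ satisfies the crossing condition of Kemppainen and Smirnov~\cite{KS}, which is conformally invariant. Hence the following hold uniformly in $D$.
\begin{itemize}
\item[(R4)] The driving functions are tight. After mapping $D$ to $\D$, the number of crossings by $\gamma$ of an annulus of fixed large modulus has exponential tails. Moreover $|P_D-\one\{\theta>\pi/2\}|\le C(\sin\theta)^c$, and
\[
\PP_D(\dist(z,\gamma)\le r)\le C\big(r\sin\theta(z)/d(z)\big)^c,\qquad 1\le r\le 9d(z)/10.
\]
\end{itemize}

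\subsection{The scaling limit and the free field}

\begin{theorem}[{\cite[Theorem~1.1(ii)]{OAI}}]\label{input}
As $r\to\infty$, the unoriented loops under $\PP$, scaled by $1/r$, converge in law to the nested whole-plane CLE$_4$. The topology is that of matchings of the macroscopic loops in the uniform distance modulo reparametrization.
\end{theorem}

The limiting loops are simple, disjoint, and locally finite. Their law is M\"obius invariant, and given the outermost loop in a disk that surrounds its center, the loops inside it form a nested CLE$_4$~\cite{KW}. Let $\Gamma$ denote the limit together with its orientations and the colors on the two sides of each loop. The coloring is a single fair bit independent of the rest, since a unit translation exchanges the colors. We always couple so that the convergence to $\Gamma$ is almost sure.

The \emph{height function} increases by $\pi$ when a strand is crossed from right to left, and lies in $2\pi\Z$ at black corners. It is defined up to a constant in $2\pi\Z$. By (R1), the expected number of loops of diameter at most $\ee r$ that surround two points at distance $tr$ is $O(\log(2\ee/t))$. As the signs are independent, small loops contribute negligibly in $L^2$ to smooth averages. These averages therefore converge, jointly with the loops, to those of a field $h=h(\Gamma)$.

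We normalize the Gaussian free field (GFF) to have covariance $-\log|x-y|+O(1)$. By the Miller--Sheffield coupling (see~\cite{ASW}), the height function of an oriented nested CLE$_4$ in a simply connected domain is a zero-boundary GFF, and it determines the oriented loops. Applying this inside larger and larger loops shows that $h$ is a whole-plane GFF modulo $2\pi$.

\subsection{Exploring an annulus}

For $r<R$, reveal the tiles outside $B_R$, and follow each strand inward from $\partial B_R$ until it leaves $B_R$ or reaches $B_r$. Let $N$ be the number of strands stopped on $\partial B_r$. Let $\F(r,R)$ record what has been explored, including orientations. The unexplored component that contains $B_r$ is a flower domain in the sense of~\cite{DM}. If $N=2$ it is a Dobrushin domain.

For a large integer $K$, put $r_k=(4K)^k$. Let $N_k$ and $D_k$ be the number and the component obtained from the pair $(r_k,Kr_k)$. We fix $K$ as in the next lemma.

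\begin{lemma}\label{fourarm}
If $K$ is large enough, then for $k<n$, conditionally on the unoriented configuration in $B_{Kr_k}$,
\[
\PP(N_i\ge4\text{ for all }k<i\le n)\le C(r_k/r_n)^{7/4}.
\]
\end{lemma}

\begin{proof}
By (R3), the probability that $\Gamma$ crosses an annulus of ratio $1/\ee$ four times is comparable to $\ee^x$ for some $x$. Suppose $x<2$. Count the $\ee$-boxes in the unit square from which four crossings reach distance one. This number has mean of order $\ee^{x-2}$ and, by (R2), second moment $O(\ee^{2x-4})$. Letting $\ee\to0$, we find with positive probability a point that lies on two loops or twice on one loop, which is impossible.

So $x\ge2$, and $\PP(N_i\ge4)\le CK^{-2}$ for all large $i$, with $C$ independent of $K$. Now apply (R2) between consecutive annuli.
\end{proof}

\section{A decay estimate for local observables}\label{local}

An \emph{arc} of $B_r$ is a piece of strand that crosses $B_r$ from boundary to boundary. An \emph{observable at scale $r$} is a complex function $f(\omega,\alpha)$ of the unoriented configuration $\omega$ in $B_r$ and an oriented arc $\alpha$, which changes sign when $\alpha$ is reversed. Let $\hat f$ be the sum of $f$ over all arcs, with their random orientations. For $D\supset B_r$ put
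\[
\av f_D=\E_D[\hat f]=\E_D\Big[\sum_{\alpha\subset\gamma}f(\omega,\alpha)\Big].
\]
By summing over subarcs we may regard $f$ as an observable at any larger scale, with the same $\av f_D$. We say that $f$ has \emph{spin one} if rotating $(\omega,\alpha)$ by $\pi/2$ multiplies it by $i$.

Fix $p=8/7$, and let $\|f\|$ be the $L^p(\PP)$ norm of $\sum_\alpha|f(\omega,\alpha)|$. For $f$ of spin one and $R\ge r$, let $\|f\|_R$ be the infimum of $\|g\|$ over spin-one observables $g$ at scale $R$ such that $\av g_D=\av f_D$ for all $D\supset B_R$. This seminorm decreases in $R$, and by (R2),
\begin{equation}\label{supbound}
|\av f_D|\le C\|f\|_R,\qquad D\supset B_{2R}.
\end{equation}

Two spin-one observables play a special role. The \emph{current} is $j(\alpha)=\int_\alpha dz$, for the arcs of the tile at the origin. The smoothed current is $J_r(\alpha)=\int_\alpha\chi_r\,dz$, where $\chi_r=r^{-2}\chi(\cdot/r)$ and $\chi$ is a smooth radial probability density supported in $\{|z|<1/2\}$. By (R3), $\|J_r\|\le C/r$. Since $\gamma$ bounds the region to its left,
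\begin{equation}\label{grad}
\av j_D=-i\nabla P_D(0),\qquad \av{J_r}_D=i\int P_D\nabla\chi_r.
\end{equation}
In the first formula $\nabla P_D$ is the discrete gradient formed from the four corners of the tile. The goal of this section is the following result, in which $d=d(0)$.

\begin{theorem}\label{ope}
\textup{(i)} Uniformly in $D$, we have $\pi\av j_D=\overline{\Phi'(0)}+o(1/d)$.

\textup{(ii)} For each spin-one observable $f$ at scale $r\ge1$ there is a number $c_f$ such that
\[
|\av f_D-c_f\av j_D|\le C(r/d)^{5/4}\|f\|_r\qquad\text{for all }D\supset B_{2r}.
\]
\end{theorem}

\subsection{Passing to the limit}

Suppose that $r\to\infty$ along a sequence, and that $f$ is an observable at scale $r$, depending on $r$, with $\|f\|$ bounded. Along a subsequence $\hat f$ has a \emph{weak limit}. By this we mean a function $Y\in L^p$ of $\Gamma$ such that $\E[\hat fG(\Gamma)]\to\E[YG(\Gamma)]$ for all bounded $G$. By Lemma~\ref{locality}, $Y$ is a function of $h$ on $\{|z|<2\}$.

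Let $\HH_s$ be generated by $h$ on $\{|z|>s\}$, and fix $8\le s<s'$. By Proposition~\ref{compact} and Lemma~\ref{locality}, the variables $X_r=\E[\hat f\mid\F(sr,s'r)]$ converge in $L^1$ along a further subsequence, and the limit $X$ is $\HH_{s/2}$-measurable. For bounded continuous $G$ we have
\[
\E[XG(X)]=\lim\E[\hat fG(X_r)]=\E[YG(X)].
\]
Thus $X=\E[Y\mid X]$, and so
\begin{equation}\label{transfer}
\|X\|_{L^p}\le\|\E[Y\mid\HH_{s/2}]\|_{L^p}.
\end{equation}
A first consequence is Schramm's formula with no assumption on the boundary.

\begin{proposition}\label{qual}
As $d(z)\to\infty$, $\pi P_D(z)-\theta(z)\to0$ uniformly in $D$.
\end{proposition}

\begin{proof}
Let $\vp$ be smooth and supported in $\{|z|<1/2\}$, and put $\vp_r=\vp(\cdot/r)$. Let $f(\alpha)$ be the integral of $\Delta\vp_r$ over the part of $B_r$ to the left of $\alpha$. Then $\pi\hat f$ is the height function tested against $\Delta\vp_r$, apart from the contributions of loops inside $B_r$, which have independent fair signs. Hence
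\[
\pi\E[Y\mid\HH_4]=\E[h(\Delta\vp)\mid\HH_4]=0.
\]
By~\eqref{transfer}, $X_r=\E[\hat f\mid\F(8r,16r)]$ tends to zero in $\PP$-probability.

Now $X_r$ depends only on the oriented configuration in $B_{16r}$, and it is also the conditional expectation of $\hat f$ under $\PP_D$. It is bounded in $L^p(\PP_D)$ by (R2). Lemma~\ref{contig} therefore gives
\[
\int P_D\Delta\vp_r=\E_D[X_r]\to0,\qquad\text{uniformly over }D\supset B_{64r}.
\]

Take a sequence $(D,z)$ with $d(z)\to\infty$. By (R4) we may assume that $\Phi(z)$ converges inside the strip, and that $P_D\circ\Phi^{-1}$ converges locally uniformly. By the last display and Koebe's theorem, the limit is harmonic. By (R4) it has boundary values $0$ and $1$ on the two sides. Being bounded, it equals $\imag(\cdot)/\pi$.
\end{proof}

With~\eqref{grad} this gives, uniformly over $D\supset B_r$,
\begin{equation}\label{Jlimit}
\pi\av{J_r}_D=\overline{\Phi'(0)}+o(1/r).
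\end{equation}

\subsection{One change of scale}

\begin{lemma}\label{reduce}
Let $f$ have spin one and scale $r\le R$. Put $\nu=49/32$ and $X_k=\av f_{D_k}\one\{N_k=2\}$. Then
\[
\|f\|_R\le C(r/R)^{\nu}\|f\|+C\sum_{8r\le r_k\le R/K}(r_k/R)^{\nu}\|X_k\|_{L^p}.
\]
\end{lemma}

\begin{proof}
Let $k$ be the largest index in the range with $N_k\le2$. We define an observable $g$ at scale $R$. If there is no such $k$, let $g=f$. If $N_k=0$, let $g=0$. If $N_k=2$, let $g(\alpha)=\av f_{D_k}$ when $\alpha$ passes through $D_k$, with the orientation induced by $\alpha$, and let $g(\alpha)=0$ otherwise.

Then $g$ has spin one. Conditioning on $\F(r_k,Kr_k)$ shows that $\av g_D=\av f_D$ for $D\supset B_R$. Lemma~\ref{fourarm} bounds $\|g\|$ as claimed, since $\nu=7/(4p)$.
\end{proof}

In the rest of this section we may round scales, so we take $r$ and $\lambda$ to be powers of $4K$.

\begin{lemma}\label{onestep}
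There is a constant $C$ such that the following holds for every $\lambda$ and all sufficiently large $r$, depending on $\lambda$. For each spin-one $f$ at scale $r$ there is a number $\mu$ with
\[
|\mu|\le Cr\|f\|_r,\qquad \|f-\mu J_r\|_{\lambda r}\le C\lambda^{-3/2}\|f\|_r.
\]
\end{lemma}

\begin{proof}
It suffices to prove the bounds along a subsequence of any sequence with $r\to\infty$ and $\|f\|\le1$. Let $Y$ and $Y'$ be weak limits of $\hat f$ and $r\hat J_r$.

The restrictions of $h$ to the circles $\{|z|=e^t\}$ form a stationary reversible Markov process. The mean $h_0$ is a standard Brownian motion on $\R/2\pi\Z$, and the Fourier coefficients $h_m$, $m\ge1$, are independent complex Ornstein--Uhlenbeck processes of rate $m$. The semigroup is hypercontractive, so after a fixed time it maps $L^p$ to $L^2$. Its decay rates below $3/2$ are $0$, $1/2$, and $1$. The corresponding eigenspaces are spanned by $1$, by $e^{\pm ih_0}$, and by $h_1,\overline{h_1}$.

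A lattice rotation by $\pi/2$ exchanges the colors, so it rotates $h$ and adds $\pi$. It multiplies $1$ by $1$ and $e^{\pm ih_0}$ by $-1$, and it multiplies exactly one of $h_1,\overline{h_1}$ by $i$. Only this last mode can occur in $\E[Y\mid\HH_s]$.

On the other hand, $\E[Y'\mid\HH_s]$ is $-i/\pi$ times the gradient at $0$ of the harmonic extension of $h$ from $\{|z|=s\}$. This is a nonzero multiple of the same mode. Hence there is $\mu'$ with $|\mu'|\le C$ such that
\[
\|\E[Y-\mu'Y'\mid\HH_s]\|_{L^p}\le Cs^{-3/2},\qquad s\ge2.
\]

Apply Lemma~\ref{reduce} to $f-\mu'rJ_r$ with $R=\lambda r$. The variables $X_k$ are bounded by (R2), so~\eqref{transfer} gives $\|X_k\|_{L^p}\le C(r/r_k)^{3/2}+o(1)$. Since $\nu>3/2$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{ope}}

Put $m(r)=r\|j\|_r$, and let $\mu$ be given by Lemma~\ref{onestep} for $f=j$. Let $D$ approximate the disk of radius $10\lambda r$ with opposite marked points. Write $j(v)$ for the current at the tile $v$. By~\eqref{supbound}, \eqref{Jlimit}, and translation invariance, for large $r$,
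\[
|\pi\av{j(v)}_D-\mu\overline{\Phi'(v)}|\le C\lambda^{-3/2}m(r)/r,\qquad |v|\le\lambda r.
\]
Average this against $\chi_{\lambda r}$. By~\eqref{grad}, summation by parts, and Proposition~\ref{qual}, the average of $\pi\av{j(v)}_D$ is $\overline{\Phi'(0)}+o(1/r)$. As $|\Phi'(0)|\asymp1/(\lambda r)$, we obtain $|\mu-1|\le C\lambda^{-1/2}m(r)+o(1)$.

Lemma~\ref{reduce} and~\eqref{Jlimit} give $\|J_r\|_{\lambda r}\le C/(\lambda r)$ for large $r$. Therefore
\begin{equation}\label{jJ}
\lambda r\|j-J_r\|_{\lambda r}\le C\lambda^{-1/2}m(r)+o(1),
\end{equation}
and $m(\lambda r)\le C+C\lambda^{-1/2}m(r)$. Taking $\lambda$ large shows that $m$ is bounded. Part (i) follows from~\eqref{supbound}, \eqref{Jlimit}, and~\eqref{jJ}, with $\lambda r\asymp d$ and $\lambda$ arbitrarily large.

By~\eqref{jJ}, Lemma~\ref{onestep} also holds with $j$ in place of $J_r$. Fix $\lambda$ so that $C\lambda^{-3/2}\le\lambda^{-5/4}$; we may assume that $r$ is large. Iteration gives numbers $\mu_k$ such that
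\[
|\mu_k|\le Cr\lambda^{-k/4}\|f\|_r,\qquad
\|f-(\mu_0+\dots+\mu_{k-1})j\|_{\lambda^kr}\le\lambda^{-5k/4}\|f\|_r.
\]
Part (ii) follows with $c_f=\sum_k\mu_k$, by~\eqref{supbound} and the boundedness of $m$. \qed

\section{Asymptotics for the winding observable}\label{winding}

Let $w$ be a continuous real lift of the direction of $\gamma$. Let $\beta_D$ be the branch of $-\arg\Phi'$ that tends to the initial value of $w$ as $a$ is approached along the normal. Define
\[
L_D(z)=\beta_D(z)+i\log\rad_D(z),\qquad L_D=L_D(0).
\]
For a subdomain whose interface is part of $\gamma$ we use the same lift $w$. Differences of the quantities $w$ and $L$ do not depend on the lift, and they are unchanged by rotation and by reversal of $\gamma$.

The current of $\gamma$ at the origin is $\frac12\sum_ee^{iw(e)}$, where $e$ runs over the sides of that tile which $\gamma$ crosses. For a random weight $X$, which may depend on $e$, we write
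\[
\av{Xj}_D=\E_D\Big[\tfrac12\sum_eX(e)e^{iw(e)}\Big].
\]

\begin{theorem}\label{windthm}
There are complex numbers $A_n$ with $A_{n+1}-A_n\to0$ such that, uniformly in $D$,
\[
\av{wj}_D=(L_D+A_n)\av j_D+o(1/d).
\]
Here $d=d(0)$, and $n$ is the largest index with $B_{2Kr_n}\subset D$.
\end{theorem}

\subsection{Three estimates}

Let $\psi$ map $D$ conformally onto $\D$ with $\psi(0)=0$. Let $\eta$ be a smooth simple curve that leaves $a$ along the normal and ends at $0$ with lifted direction $w_{\rm end}$. The turning tangent theorem gives
\begin{equation}\label{hopf}
w_{\rm end}-\beta_D(0)=(\text{increment of $\arg\psi$ along $\eta$})+\theta(0)-\pi/2.
\end{equation}
Indeed, this is immediate when $\psi(\eta)$ is a radius, and the difference of the two sides lies in $2\pi\Z$ and is continuous under isotopy.

\begin{lemma}\label{windmom}
Let $D'$ be a random Dobrushin subdomain of $D$ whose interface is part of $\gamma$. Suppose that $D'\supset B_r$ and that a marked side of $D'$ lies on $\partial B_r$. Then for every $q<\infty$, the $L^q(\PP_D)$ norm of $L_{D'}-L_D$ on the event that $D'$ is defined is at most $C_q\log(2d/r)$. The same holds for $w(e)-L_D$, with $r=1$.
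\end{lemma}

\begin{proof}
The imaginary part is controlled by~\eqref{crad}. For the real part, assume by reversal that the initial side $a'$ of $D'$ lies on $\partial B_r$. Continue $\gamma$ from $a'$ straight to $0$, rounding the corner, and apply~\eqref{hopf} in $D$ and in $D'$. By the Beurling and Koebe estimates, the straight segment contributes $O(1)$ in either domain.

It remains to bound the increment of $\arg\psi$ along $\gamma$ up to $a'$. This part of $\psi(\gamma)$ stays in $\{|z|\ge cr/d\}$. Cut it into consecutive pieces, ending each piece when it has moved by half its initial distance to $0$. Each piece changes the argument by less than one. The number of pieces that start in a given dyadic annulus is at most the total number of crossings of a bounded family of annuli. Now use (R4). The argument for $w(e)$ is the same.
\end{proof}

If $\gamma$ reaches $B_s$, let $D^s$ be the domain left after exploring $\gamma$ from both ends until it first reaches $B_s$.

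\begin{lemma}\label{mart}
Fix $M<\infty$. As $s\to\infty$, uniformly over $D\supset B_s$ with $d\le Ms$,
\[
\av{(L_{D^s}-L_D)j}_D=o(1/s).
\]
\end{lemma}

\begin{proof}
By reversal and the domain Markov property, it suffices to treat the exploration from $a$ alone, up to the hitting time $\tau$ of $B_s$. Write $D(t)$ for the domain at time $t$. Theorem~\ref{ope}(i), Lemma~\ref{windmom}, and (R4) give
\begin{equation}\label{crude}
|\av{(L_{D(\tau)}-L_D)j}_D|\le C_Ms^{-1}\PP_D(\tau<\infty)^{1/2}\le C_Ms^{-1}(\sin\theta(0))^c.
\end{equation}
So we may consider a sequence of domains in which $\theta(0)$ converges in $(0,\pi)$.

Let $g_t$ be the Loewner maps onto $\Half$, normalized by $|g_0(0)|=1$, and put $Z_t=g_t(0)-W_t$ and $\theta_t=\arg Z_t$. By Proposition~\ref{qual}, for $z\in B_{s/2}$ the process $\arg(g_t(z)-W_t)$, stopped at $\tau$, is within $o(1)$ of the martingale $\pi P_{D(t)}(z)$. In a subsequential limit of $(W_{\cdot\wedge\tau},\tau)$ these processes are therefore martingales. The usual argument with It\^o's formula and L\'evy's characterization (see~\cite{LSW,Smi}) shows that $W=2B$ up to the stopping time $\tau$.

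At the origin we have $\Phi_t'=g_t'/Z_t$ and
\[
\overline{L_{D(t)}}=\theta_t+i\log g_t'-i\log(2\imag Z_t).
\]
For SLE$_4$,
\[
d\Phi_t'=\frac{2\Phi_t'}{Z_t}\,dB_t,\qquad
d\overline{L_{D(t)}}=-2\imag\frac1{Z_t}\,dB_t+2i\Big(\frac1{|Z_t|^2}-\frac1{Z_t^2}\Big)dt.
\]
The drift cancels the covariation, because $-4Z^{-1}\imag Z^{-1}=2i(Z^{-2}-|Z|^{-2})$. Hence $(L_{D(t)}-L_D)\overline{\Phi_t'}$ is a local martingale.

Let $\sigma$ be the first time at which $t=T$, $|Z_t|\ge T$, or $\imag Z_t\le1/T$. Up to $\sigma\wedge\tau$, the last process multiplied by $s$ is a bounded continuous functional of the driving function. By Theorem~\ref{ope}(i), therefore,
\[
\av{(L_{D(\sigma\wedge\tau)}-L_D)j}_D=o(1/s).
\]
By~\eqref{crude} in $D(\sigma)$, what remains is at most $C_Ms^{-1}\E[(\sin\theta_\sigma)^c;\sigma<\tau]$. This expectation becomes small as $T\to\infty$, since $\sin\theta_t\to0$ for SLE$_4$.
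\end{proof}

\begin{lemma}\label{far}
Let $B_s\subset D'\subset D''$ be Dobrushin domains with the same marked sides, both on $\partial B_s$. Suppose that $\partial D'\cap D''$ does not enter $B_\rho$, where $\rho\ge s$. Then
\[
|L_{D'}-L_{D''}|\le C,\qquad |\Phi_{D'}'(0)|\,|L_{D'}-L_{D''}|\le C/\rho.
\]
\end{lemma}

\begin{proof}
The first bound follows from~\eqref{hopf} for the segment from $a$ to $0$. So we may assume that $\delta=s/\rho$ is small.

In both domains the crosscut $[a,0]\cup[0,b]$ separates the two boundary arcs. By the Beurling estimate, on $\partial D'\cap D''$ the two functions $\theta$ differ by $O(\delta^{1/2})$, and so do the two Green's functions with pole at $0$. Brownian motion from $B_s$ reaches this set with probability $O(\delta^{1/2})$. Both differences are thus $O(\delta)$ in $B_s$, which gives
\[
|\Phi_{D'}'(0)-\Phi_{D''}'(0)|\le C/\rho,\qquad |\imag(L_{D'}-L_{D''})|\le C\delta.
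\]

Also $\log|\psi_{D'}/\psi_{D''}|=O(\delta)$ in $B_s$, and both maps vary little near $a$ by the Beurling estimate. So~\eqref{hopf} shows that $|\beta_{D'}(0)-\beta_{D''}(0)|<1$ for small $\delta$. Consequently $|\Phi_{D'}'(0)|\,|\beta_{D'}(0)-\beta_{D''}(0)|\le C|\Phi_{D'}'(0)-\Phi_{D''}'(0)|$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{windthm}}

For a strand through the tile at the origin, put $L_{-1}=w(e)$. For $k\ge0$ put $L_k=L_{D_k}$ if $N_k=2$, and $L_k=L_{k-1}$ otherwise. Then $f_k=(L_{k-1}-L_k)j$ is a spin-one observable at scale $Kr_k$, and
\begin{equation}\label{telescope}
\av{(w-L_D)j}_D=\sum_{k=0}^n\av{f_k}_D+\av{(L_n-L_D)j}_D.
\end{equation}

The observable $f_k$ vanishes unless $N_k=2$. Let $i<k$ be the largest index with $N_i\le2$, if there is one. As in Lemma~\ref{reduce}, we may replace $f_k$ by its conditional expectation given the exploration at scale $r_i$. This is either zero or $(L_{D_i}-L_{D_k})\av j_{D_i}$. Lemma~\ref{fourarm}, Lemma~\ref{windmom} in $D_k$, and H\"older's inequality then give
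\[
\|f_k\|_{Kr_k}\le C\sum_{i\le k}r_i^{-1}(r_i/r_k)^{3/2}\le C/r_k.
\]
By Theorem~\ref{ope}(ii) there are numbers $c_k$, independent of $D$, such that
\begin{equation}\label{fk}
|\av{f_k}_D-c_k\av j_D|\le C(r_k/d)^{1/4}/d,\qquad k\le n.
\end{equation}

We claim that for $k=n-m$, with $m$ fixed,
\begin{equation}\label{top}
\av{(L_k-L_D)j}_D=o(1/d).
\end{equation}
Let $s=r_l$, where $k-l$ is large and fixed. By Lemma~\ref{mart} we may replace $L_D$ by $L_{D^s}$. Let $i\le k$ be the largest index with $N_i\le2$.

If $i<l$, the weight $L_k-L_{D^s}$ is determined by the exploration at scale $r_i$. As above, these cases and the case in which there is no such $i$ contribute at most
\[
C_m\sum_{i<l}r_i^{-1}(r_i/r_k)^{3/2}\le C_m(s/d)^{1/2}/d.
\]

If $i\ge l$ and $\gamma$ passes through $D_i$, write
\[
L_k-L_{D^s}=(L_{D_i}-L_{D_i^s})+(L_{D_i^s}-L_{D^s}).
\]
The first term contributes $o(1/d)$ by Lemma~\ref{mart} in $D_i$. For the second, we condition further on $D_i^s$, and use Theorem~\ref{ope}(i) and Lemma~\ref{far} with $\rho=r_i$. By Lemma~\ref{fourarm} and (R4), its contribution is at most
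\[
o(1/d)+C\sum_{l\le i\le k}r_i^{-1}(r_i/r_k)^{7/4}(s/r_i)^c\le o(1/d)+C_m(s/d)^c/d.
\]
Since $s/d$ can be taken arbitrarily small, \eqref{top} follows.

Subtracting two instances of~\eqref{top} gives $\av{f_{n-m}}_D=o(1/d)$ for each fixed $m$. Use this and~\eqref{fk} in approximate disks, where $|\av j_D|\ge c/d$. We get $\limsup|c_k|\le C(4K)^{-m/4}$ for every $m$, so $c_k\to0$.

Put $A_n=\sum_{k\le n}c_k$. In~\eqref{telescope}, estimate the terms with $k\le n-m$ by~\eqref{fk}. For the remaining $k$, both $\av{f_k}_D$ and $c_k\av j_D$ are $o(1/d)$. Letting $m\to\infty$ completes the proof. \qed

\section{The Laplacian of $P_D$ and proof of Theorem~\ref{main}}\label{proofmain}

The next identity is the exact relation satisfied by the observable of~\cite{DC}. We include its short proof.

\begin{lemma}\label{curv}
For every tile in $D$, the expected total turning of $\gamma$ in that tile is zero.
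\end{lemma}

\begin{proof}
Fix all the other tiles, and suppose that $\gamma$ reaches the given one. For one of its two states, $\gamma$ passes once and turns by $\pm\pi/2$, and the other quarter circle lies on a loop. For the other state, this loop is absorbed into $\gamma$, which turns twice by $\mp\pi/2$. The first state has twice the weight of the second.
\end{proof}

Call $\vp$ a \emph{test function for $(z,R)$} if it is supported within distance $R/2$ of $z$ and its derivatives of order $m\le3$ are $O(R^{-m})$.

\begin{proposition}\label{laplace}
Fix $M<\infty$. As $R\to\infty$, uniformly over $D$, over $z$ with $R\le d(z)\le MR$, and over real test functions $\vp$ for $(z,R)$,
\[
\int\big(\pi P_D\log R-\Lambda(\theta)\big)\Delta\vp\to0.
\]
\end{proposition}

\begin{proof}
Multiply the identity of Lemma~\ref{curv} by $\vp(v)$, sum over the tiles $v$, and sum by parts along $\gamma$. If $v_e^-$ and $v_e^+$ are the tiles before and after the side $e$, we get
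\[
\E_D\sum_{e\in\gamma}\big(w(e)-\beta_D(z)\big)\big(\vp(v_e^+)-\vp(v_e^-)\big)=0.
\]
Apply the trapezoidal rule to each increment of $\vp$. By Lemma~\ref{windmom} the total error is $O(R^{-1}\log R)$. Theorem~\ref{windthm} then gives
\begin{equation}\label{weak}
\real\sum_v\overline{\nabla\vp(v)}\,\big(L_D(v)-\beta_D(z)+A\big)\av{j(v)}_D=o(1).
\end{equation}
Here $A=o(\log R)$ can be taken independent of $v$, because $A_{n+1}-A_n\to0$.

Write the bracket as $(i\log R+A)+H(v)$. The function $H$ is bounded on the support of $\vp$ by Koebe's theorem. By~\eqref{grad} and (R4),
\[
\sum_v\overline{\nabla\vp(v)}\,i\av{j(v)}_D=-\int P_D\Delta\vp+O(R^{-c}).
\]

In the term that contains $H$, Theorem~\ref{ope}(i) lets us replace $\pi\av{j(v)}_D$ by $\overline{\Phi'}=-i\nabla\theta$. By~\eqref{crad}, $H=i\log(2\sin\theta)-i\,\overline{\log\Phi'}+\text{const}$. Thus $H\overline{\Phi'}$ is the sum of $-\nabla(\Lambda\circ\theta)$ and an antiholomorphic function, and the latter integrates to zero against $\overline{\nabla\vp}$. So~\eqref{weak} becomes
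\[
-(1+o(1))\log R\int P_D\Delta\vp+\frac1\pi\int\Lambda(\theta)\Delta\vp=o(1).
\]
The second integral is bounded, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $z_0$, and put $\ell=\log d(z_0)$ and $u=\pi P_D-\theta-\Lambda(\theta)/\ell$. We must show that $u(z_0)=o(1/\ell)$. By (R4),
\begin{equation}\label{ubound}
|u|\le C(\sin\theta)^c.
\end{equation}

Let $\vp$ be a test function for $(z,R)$, where $e^{\ell/2}\le R\le d(z)/2$. Explore $\gamma$ until it reaches a tile within distance $R$ of $z$. If this never happens, the indicator of the left side is constant on the support of $\vp$. If it does happen, Proposition~\ref{laplace} bounds $\int P\Delta\vp$ in the remaining domain by $C/\ell$. With (R4), and the H\"older continuity of $\Lambda$, this gives
\begin{equation}\label{dominate}
\Big|\int u\Delta\vp\Big|\le\frac C\ell\Big(\frac{R\sin\theta(z)}{d(z)}\Big)^c.
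\end{equation}

Let $G$ be the Green's function of $D$ with its pole at $z_0$ smoothed at scale $e^{\ell/2}$, so that $-\Delta G$ is a probability density. By (R4), $u(z_0)=-\int u\Delta G+O(e^{-c\ell})$. Take a Whitney partition of unity on $D$ by test functions $\zeta_i$ for pairs $(z_i,R_i)$, where
\[
R_i=\tfrac1{10}\min\big\{d(z_i),\,\max\{|z_i-z_0|,10e^{\ell/2}\}\big\}.
\]
By Harnack's inequality, $G\zeta_i$ is $G(z_i)$ times a test function.

Let $\psi$ map $(D,z_0)$ onto $(\D,0)$. Say that $i$ has level $m$ if $1-|\psi(z_i)|\asymp e^{-m}$, or if $z_i$ is near $z_0$ and $R_i\asymp e^{-m}d(z_0)$. There are $O(e^m)$ indices of the first kind. For them $G(z_i)=O(e^{-m})$, and the average of $(\sin\theta(z_i))^c$ is $O(e^{-cm})$, wherever $\psi(a)$ and $\psi(b)$ are. There are $O(1)$ indices of the second kind, and for them $G(z_i)=O(m+1)$.

By~\eqref{ubound} we may therefore write $\int u\Delta G=\sum_i\int u\Delta(G\zeta_i)$, and the indices of the first kind with $m>\ell/10$ contribute $O(e^{-c\ell})$. All other indices have $R_i\ge e^{\ell/2}$ by Koebe's theorem, so by~\eqref{dominate} level $m$ contributes at most $Ce^{-cm}/\ell$. Finally, each fixed level contributes $o(1/\ell)$ by Proposition~\ref{laplace}. Summing over $m$ completes the proof.
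\end{proof}

\section{Moments of the driving function and proof of Theorem~\ref{driving}}\label{moments}

Identify $D$ with $\Half$, and put $\ell=\log R$, $Z_t=g_t(z)-W_t$, and $\theta_t=\arg Z_t$. Let $\tau\le T$ be a stopping time. Let $z$ lie in a fixed bounded set, with $\imag z\ge\ell^{-2}$, and suppose that the hull stays at distance at least one from $z$ up to time $\tau$. By Koebe's theorem, the lattice distance $d$ from $z$ to the boundary satisfies $\log d\sim\ell$ during this time.

The conditional probability that $z$ lies to the left of $\gamma$ is a martingale. Theorem~\ref{main} therefore gives
\[
\ell\,\E[\theta_\tau-\theta_0]=-\E[\Lambda(\theta_\tau)-\Lambda(\theta_0)]+o(1).
\]
As in Lemma~\ref{mart}, every subsequential limit of the stopped driving function is a stopped copy of $2B$. For that process the drift of $\Lambda(\theta_t)$ is
\[
2\Lambda''(\theta_t)(\imag Z_t^{-1})^2=\imag Z_t^{-2}.
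\]
Hence
\begin{equation}\label{laurent}
\imag\E\Big[\ell\log\frac{Z_\tau}z+\int_0^\tau\frac{dt}{Z_t^2}\Big]=o(1).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{driving}(i)]
Outside a disk that depends only on $T$, the expectation in~\eqref{laurent} is holomorphic in $z$, with real Laurent coefficients. Its imaginary part is $O(\ell\imag z)$. So~\eqref{laurent} holds uniformly on a fixed large circle, including the points near the real axis, and each coefficient is $o(1)$. Since $g_\tau(z)=z+2\tau/z+O(z^{-2})$, the first two coefficients are
\[
-\ell\,\E[W_\tau]\qquad\text{and}\qquad\ell\,\E[2\tau-W_\tau^2/2]+\E[\tau].\qedhere
\]
\end{proof}

For the upper bound in (ii) we use the quantitative Skorokhod embedding of~\cite[Section~6]{BJK}, which refines that of~\cite{LSW}. It is written there for $\kappa=2$, and its proof uses only the hypotheses below.

\begin{lemma}[\cite{BJK}]\label{embed}
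Let $W$ be a continuous process started at $0$. Divide time into successive steps, each of which ends when $\Delta t=\eta^2$ or $|\Delta W|=\eta$. Suppose that on bounded time intervals the conditional expectations of $\Delta W$ and $(\Delta W)^2-\kappa\Delta t$ are $O(\eta^3)$. Then for small $\eta$ there is a coupling in which $\sup_{t\le T}|W_t-\sqrt\kappa B_t|\le\eta^{1/2-\ee}$ with probability at least $1-\eta^{1/2-\ee}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{driving}(ii)]
While $t$ is bounded and $|W_t|\le\ell$, Koebe's theorem shows that the quantity $R$ for the slit domain, with the map $g_t-W_t$, is at least $R\ell^{-C}$. Part (i) then gives the hypotheses of Lemma~\ref{embed} with $\kappa=4$ and $\eta=\ell^{-1/3}$. To apply the lemma, continue $W$ by an independent copy of $2B$ after $|W|$ reaches $\ell$. In the resulting coupling, this happens before time $T$ only if the coupling fails or $|2B|$ reaches $\ell-1$. The upper bound follows.

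For the lower bound take $\tau=T$ and $z=xe^{i\pi/4}$, with $x$ large and fixed. The hull stays in $\{\imag z\le2\sqrt T\}$, so $\theta_T$ is a bounded Lipschitz function of $W\in C[0,T]$. Its mean under $2B$ is $\theta_0$. By~\eqref{laurent}, $\ell\,\E[\theta_T-\theta_0]$ converges to the SLE$_4$ value of $-\imag\E\int_0^TZ_t^{-2}dt$. This value is asymptotic to $T/x^2$ as $x\to\infty$, and so it is not zero.
\end{proof}

\section{Some remarks on the optimality of the rate}\label{remarks}

For SLE$_\kappa$, the derivative in $\theta$ of the left-passage probability is proportional to $(\sin\theta)^{8/\kappa-2}$~\cite{SchF}. With $\kappa=4+2/\log d$, its first-order expansion is exactly the formula of Theorem~\ref{main}. The two theorems thus describe the same effective parameter.

Theorem~\ref{main} and Theorem~\ref{driving}(i) are sharp, including their constants, and they rule out a polynomial rate in every domain. The two exponents in Theorem~\ref{driving}(ii) do not match. We have not determined the optimal power of $\log R$ for a pathwise coupling.

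\appendix

\section{Compactness of conditional expectations}\label{appA}

We show that, after an annulus has been explored, the microscopic details of its inner boundary are forgotten. Lengths are rescaled by $r$, so that $B_r$ becomes the square $[-1,1]^2$, and distances are in the supremum norm.

Let $S=[-s,s]^2$ with $s\ge8$, and let $a_1,\dots,a_{2k}$ be distinct points of $\partial S$, none of them a corner. Choose polygonal arcs $I_i\subset S$ from $a_i$ to $0$ that are disjoint except at $0$ and normal to $\partial S$ near $a_i$. Choose $t_0<1/10$ so that, within distance $10t_0$ of $a_i$, the arc $I_i$ is straight and there is no other $I_j$ and no corner of $S$.

For $t<t_0$, call a polygon $U$ \emph{$t$-adapted} if it has the following properties.
\begin{itemize}
\item It contains $\{z\in S:\dist(z,\partial S)\ge2t\}$.
\item Its boundary consists of arcs $\sigma_1,\dots,\sigma_{2k}$ separated by \emph{ends}, and the $i$th end lies within distance $t$ of $a_i$.
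\item Followed from $0$, the arc $I_i$ first leaves $U$ through the $i$th end.
\end{itemize}
Approximate the $\sigma_i$ by lattice paths of alternating colors. Let $\phi_U^\xi$ be the random-cluster measure in $U$ with these paths present, the black ones wired together, and an arbitrary boundary condition $\xi$ on the ends.

Let $\Xi$ record the configuration in $[-1,1]^2$, together with the monochromatic connections in $U$ among the $\sigma_i$ and from the corners in $[-1,1]^2$ to the $\sigma_i$. A \emph{gate} at an end is a crosscut that separates this end from $[-1,1]^2$ and consists of a black path, one tile side, and a white path. Each of the two paths must be attached to the adjacent $\sigma_i$ of its color. If there are gates at all ends, then $\Xi$ is determined by the central part of $U$, and the conditional law of that part does not depend on what lies behind the gates.

\begin{lemma}\label{gates}
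For large $r$, the laws of $\Xi$ under any two measures $\phi_U^\xi$ are within $C(t/t_0)^c$ in total variation. Under each of them there are gates at all ends with probability at least $1-C(t/t_0)^c$. The constants depend only on $k$.
\end{lemma}

\begin{proof}
For $2t\le u\le4t_0$, let $c_i(u)$ be the component of $U\cap\{\|z-a_i\|=u\}$ that meets $I_i$. It joins the two arcs adjacent to the $i$th end. Let $F$ be a bounded function of $\Xi$. Let $\osc(u)$ be the oscillation of its conditional expectation given $\xi$ and the configuration behind all the $c_i(u)$. For the first assertion it suffices to show that
\begin{equation}\label{osc}
\osc(u/4)\le(1-c)\osc(4u),\qquad 8t\le u\le t_0.
\end{equation}
Let $\phi$ and $\phi'$ be two conditional laws given what lies behind the $c_i(u/4)$. Let $V$ be the conditional expectation of $F$ at radius $4u$, normalized affinely to have range $[0,1]$.

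Let $T_i$ be the square of side $u$ between $c_i(u)$ and $c_i(2u)$ that is bisected by $I_i$. Consider tuples $\alpha=(\alpha_i)$, where $\alpha_i$ is an arc of $T_i$ from $c_i(u)$ to $c_i(2u)$ whose black side faces the black boundary arc. Let $N$ be the number of tuples present. By (R1)--(R3),
\[
\sum_\alpha\min\{\phi(\alpha),\phi'(\alpha)\}\ge c,\qquad \phi[N^2]+\phi'[N^2]\le C.
\]

Condition on the presence of $\alpha$, which fixes only the tiles that it visits. The arc $\alpha_i$ cuts the region between $c_i(u)$ and $c_i(2u)$ into two quadrilaterals, one with black lateral sides and one with white lateral sides. In the first, couple the two measures so that both dominate the measure with the least favorable conditions on the two crosscuts. In the dominated configuration, explore the white cluster of $c_i(u)$. By (R1), with probability at least $c$ it does not reach $c_i(2u)$. This produces a common black crossing, with nothing explored beyond it.

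Do the same, with the appropriate color, in each of the other quadrilaterals. With probability at least $c$ we obtain common gates. We can then complete the two configurations identically in the central part, so that they give the same value of $V$. Thus $\phi[V\mid\alpha]+\phi'[1-V\mid\alpha]\ge c$.

Summing over $\alpha$ gives $\phi[NV]+\phi'[N(1-V)]\ge c$. By the Cauchy--Schwarz inequality, $\phi[V]+\phi'[1-V]\ge c$, which is~\eqref{osc}. The same argument shows that gates exist at each scale with conditional probability at least $c$. This proves the second assertion.
\end{proof}

\begin{proposition}\label{compact}
Let $r\to\infty$, let $f$ be observables at scale $r$ with $\|f\|$ bounded, and fix $8\le s<s'$. Along a subsequence, $X_r=\E[\hat f\mid\F(sr,s'r)]$ converges in $L^1$ to a function of the restriction of $\Gamma$ to $\{|z|>s/2\}$.
\end{proposition}

\begin{proof}
\emph{Step 1: the limiting domain.} The coordinates of a loop have only countably many local extreme values. By translation invariance, almost surely no loop of $\Gamma$ touches a side of either square without crossing it, and no loop passes through a corner. The explored arcs therefore converge, with their colors and orientations, to the corresponding arcs of $\Gamma$.

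These arcs bound a simply connected domain $D^\infty$ with locally connected boundary and distinct tips $a_1,\dots,a_{2k}\in\partial S$. If $k=0$ then $X_r=0$, so assume $k\ge1$. Since the loops of $\Gamma$ are simple and disjoint, each loop in $D^\infty$ is compactly contained in it. The $k$ strands that join the tips meet the boundary only at the tips.

Let $\psi$ map $D^\infty$ onto $\D$, and put
\[
U=\psi^{-1}\big(\{z:|z|<1-\eta_2,\ |z-\psi(a_i)|>\eta_1\text{ for all }i\}\big).
\]
Given $t$, this domain has the properties of a $t$-adapted polygon if $\eta_1$ is small and $\eta_2$ is much smaller. As $\eta_2\to0$, the following event has probability tending to one.
\begin{itemize}
\item[($*$)] The strands avoid the $\sigma_i$ and do not separate any $\sigma_i$ from the corresponding boundary arc. No loop in the domain of diameter at least $t_0$ meets or surrounds a point of any $\sigma_i$.
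\end{itemize}
We may replace $U$ by a nearby polygon from a fixed countable family, chosen as a function of the explored arcs of $\Gamma$. With probability tending to one, this choice agrees with an $\F(sr,s'r)$-measurable one. By Theorem~\ref{input}, for most outcomes of the lattice exploration, ($*$) then has conditional probability close to one on the lattice.

\emph{Step 2: replacing the domain by $U$.} Let $\phi^*$ be the random-cluster measure in the lattice flower domain with all black boundary arcs wired together. Its density with respect to the true unoriented conditional law is bounded in terms of $k$. So ($*$) is also very likely under $\phi^*$.

Couple $\phi^*$ monotonically with the measure in which the black $\sigma_i$ are forced to be present. In the unforced configuration, explore the white clusters that meet these paths. Outside these clusters the two configurations can be taken equal. On ($*$) the clusters have diameter less than $t_0$, and they affect neither $[-1,1]^2$ nor the strands. Force the white $\sigma_i$ in the same way.

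On ($*$), no white circuit surrounds a black $\sigma_i$, so each black $\sigma_i$ is now connected to the black boundary. Wiring them all to the boundary multiplies the measure by a bounded density that is constant on this event. It therefore changes the measure very little. The resulting law in $U$ is a mixture of the measures $\phi_U^\xi$.

When there are gates, the strand from $a_i$ passes through the $i$th gate. Then $\Xi$ determines how the tips are paired, and which arcs of $[-1,1]^2$ lie on which strand. By Lemma~\ref{gates}, the joint $\phi^*$-law of these data and the configuration in $[-1,1]^2$ is close in total variation to a law that depends only on $r$ and the colored polygon $U$. The error can be made arbitrarily small in probability by the choice of $t,\eta_1,\eta_2$.

\emph{Step 3: conclusion.} Conditioning on the orientations at the tips reweights $\phi^*$ by a bounded function $\Theta$ of the pairing. Thus $X_r=\phi^*[\Theta F]/\phi^*[\Theta]$, where $F$ is the sum of $f$ over the arcs that lie on the $k$ strands. The denominator is bounded away from zero in probability, because there are finitely many pairings and $\Theta$ is positive on the one that actually occurs. Also $F$ is bounded in $L^p$ by (R2).

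Hence $X_r$ is arbitrarily close in probability to a ratio of two bounded numbers that depend only on $r$, $U$, and the colors and orientations at the tips. Pass to a subsequence along which all of these countably many numbers converge. Then $X_r$ converges in probability to a function of the explored arcs of $\Gamma$. The convergence holds in $L^1$ because $X_r$ is bounded in $L^p$.
\end{proof}

\begin{lemma}\label{contig}
Let $A_R$ be events for the oriented configuration in $B_R$, with $\PP(A_R)\to0$ as $R\to\infty$. Then $\PP_D(A_R)\to0$ uniformly over $D\supset B_{4R}$.
\end{lemma}

\begin{proof}
Reveal $B_R$, and follow its strands outward until they return or reach $\partial B_{2R}$. This produces some closed loops and some arcs. By (R2), their unoriented law under $\PP_D$ has bounded density with respect to $\PP$. As in Step~1 above, outside an event of small probability there are at most $k$ arcs, with endpoints at mutual distance at least $\ee R$.

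Given such an outcome, every planar pairing of these endpoints through the exterior has $\PP$-probability at least $c(k,\ee)$. Indeed, by (R1) we can extend each black or white boundary arc into the exterior of $B_{2R}$ near one of its endpoints, and then join these extensions along disjoint corridors. In particular, with probability at least $c(k,\ee)$ the arcs lie on distinct loops.

So every choice of orientations of the arcs has conditional $\PP$-probability at least $2^{-k}c(k,\ee)$. The closed loops have independent fair orientations under both measures. Outside the exceptional event, the oriented law under $\PP_D$ therefore has bounded density too.
\end{proof}

\section{Locality with respect to the free field}\label{appB}

The argument below uses reflection positivity of the height function, which also plays a central role in~\cite{DKLM,OAI}.

\begin{lemma}\label{locality}
\textup{(i)} For every open set $V$, the restriction of $\Gamma$ to $V$ is a function of $h|_V$, taken modulo $2\pi$.

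\textup{(ii)} Let $Y$ be a weak limit of $L^p$-bounded functions of the oriented configuration in $B_r$. Then $Y$ is a function of $h$ on $\{|z|<2\}$.
\end{lemma}

\begin{proof}
\emph{Step 1: half-planes.} Let $\vartheta$ reflect the height function in a line made of tile sides. In a symmetric domain, given the heights on the line, the two halves are independent and are mirror images in law. In the infinite-volume limit this gives $\E[F\,\vartheta F]\ge0$ for real $F$ that depend on one half.

Let $H$ be a horizontal or vertical half-plane. Let $G$ be a weak limit of functions, bounded by one, of the configuration outside $H$. The Cauchy--Schwarz inequality passes to the limit and gives
\[
|\E[FG]|^2\le\E[F\,\vartheta F]
\]
for all real square-integrable functions $F$ of $h|_H$. By the Markov property of the GFF, the right side vanishes if $\E[F\mid h|_{H^c}]=0$. The same applies after multiplying $G$ by a bounded continuous function of finitely many averages of $h$ outside $H$. Hence
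\begin{equation}\label{half}
\E[G\mid h]\text{ is a function of }h|_{H^c}.
\end{equation}
In particular, $\Gamma$ outside $\overline H$ is conditionally independent of $h|_H$ given $h|_{H^c}$. By M\"obius invariance of $(\Gamma,h)$, this also holds when $H$ is a disk.

\emph{Step 2: proof of (i).} By a covering argument, it suffices to show that a bounded function $G$ of $\Gamma$ in the unit disk is a function of $h$ in any slightly larger disk $V$. Let $\mathcal L$ be the outermost loop in $\{|z|<R\}$ that surrounds $0$. For large $R$ it surrounds $\overline V$ with high probability. Let $h^{\mathcal L}$ be the field inside $\mathcal L$, normalized to have boundary value zero. By the Miller--Sheffield coupling, $G$ is a function of $h^{\mathcal L}$, $\mathcal L$, and the color of $\mathcal L$.

Let $H$ be a disk whose closure lies inside $\mathcal L$ and outside the closed unit disk. By Step~1, $G$ is unchanged when the field in $H$ is resampled. It is thus invariant under adding functions from $C_c^\infty(H)$ to the field. As $H$ varies, these functions span a dense subspace of the Dirichlet space of the region between the unit circle and $\mathcal L$. By the Gaussian zero-one law, $G$ depends on the field only through $h^{\mathcal L}|_V$.

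Write $h^{\mathcal L}|_V=\tilde h+\pi m$, where $\tilde h$ is the representative of $h|_V$ for which a fixed smooth average lies in $[0,2\pi)$. The parity of the integer $m$ gives the color of $\mathcal L$, so $G$ is a function of $(\tilde h,\mathcal L,m)$.

We have $m=m_1+m_2$, where $m_2$ is the sum of the signs of the loops inside $\mathcal L$ that surround $\{|z|\le\log R\}$. By (R1), with high probability there are at least $c\log R$ such loops, while $m_1=o(\sqrt{\log R})$. Condition on everything except these signs. By the local limit theorem, the law of $m$ then depends, up to $o(1)$ in total variation, only on the number of these loops and the color of $\mathcal L$. By (R2), that number, that color, and $\mathcal L$ are asymptotically independent of $\Gamma$ in $V$.

Thus $(\mathcal L,m)$ is asymptotically independent of $(G,\tilde h)$ in total variation. Letting $R\to\infty$ shows that $G$ is a function of $\tilde h$.

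\emph{Step 3: proof of (ii).} By (i), $Y$ is a function of $h$. After truncation, apply~\eqref{half} to the four half-planes whose union is the exterior of $[-1,1]^2$. Then $Y$ is invariant under adding any smooth function with compact support in this exterior. The zero-one law completes the proof.
\end{proof}

\end{document}
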